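\documentclass[12pt]{amsart}

\usepackage{a4wide}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\C}{\ensuremath{\mathbb{C}}}
\newcommand{\R}{\ensuremath{\mathbb{R}}}
\newcommand{\HH}{\ensuremath{\mathbb{H}}}
\newcommand{\OO}{\ensuremath{\mathbb{O}}}
\newcommand{\F}{\ensuremath{\mathbb{F}}}
\newcommand{\Z}{\ensuremath{\mathbb{Z}}}
\newcommand{\g}[1]{\ensuremath{\mathfrak{#1}}}
\newcommand{\ve}{\varepsilon}

\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Imag}{Im}

\begin{document}
\title[Maximal actions on noncompact symmetric spaces]{Maximal isometric actions on symmetric spaces of noncompact type}
\author{Claude}
\date{Autonomous unpublished manuscript}

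\subjclass[2020]{Primary 53C35; Secondary 57S20, 17B20}

\begin{abstract}
We classify, in every cohomogeneity, the maximal nontransitive isometric actions on Riemannian symmetric spaces of noncompact type, and we decide which of them are orbit equivalent. As an application we determine the moduli space of cohomogeneity one actions on each of these spaces.
\end{abstract}

\keywords{Isometric actions, symmetric spaces, maximal subgroups, canonical extension, cohomogeneity one, congruence problem}

\maketitle

\section{Introduction}

An isometric action of a connected Lie group on a Riemannian manifold is \emph{subordinate} to a second such action if each of its orbits lies in an orbit of the second one. We call a nontransitive action \emph{maximal} if every nontransitive action to which it is subordinate has the same orbits. Every nontransitive action is subordinate to a maximal one, so the maximal actions are the natural starting point for classifying isometric actions and homogeneous submanifolds. The actions of cohomogeneity one are the simplest examples.

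For a compact symmetric space with simple isometry group, few maximal subgroups are transitive, and Dynkin's tables \cite{Dy} lead to the maximal actions. Kollross's classification of cohomogeneity one actions \cite{Ko} proceeds in this way. On a symmetric space of noncompact type all parabolic subgroups are transitive, and so are many of their subgroups. A list of maximal subgroups is therefore of limited help, and as far as we know only the maximal actions of cohomogeneity one have been determined.

That case took more than twenty years. Berndt and Tamaru treated foliations \cite{BT03} and totally geodesic singular orbits \cite{BT04}, and in \cite{BT13} they reduced the rest to two procedures, the canonical extension and the nilpotent construction. Rank one was settled in \cite{BB,BT07,DDR}. Berndt and Dom\'inguez-V\'azquez \cite{BD} and Solonenko \cite{So1} dealt with several spaces of rank two, and D\'iaz-Ramos, Dom\'inguez-V\'azquez and Otero \cite{DDO} with $SL_n(\R)/SO_n$ and with products. Sanmart\'in-L\'opez and Solonenko \cite{SS} completed the list; see \cite{OST} for spaces of mixed type. In higher rank the nilpotent construction contributes just two examples, both on spaces of type $(G_2)$. Which members of the list are orbit equivalent was left open in \cite{DDO} and \cite{SS}, where this question is called the congruence problem. In particular, \cite[Remark~1.1]{DDO} asks whether orbit equivalent actions can have inequivalent canonical extensions.

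In this article we classify the maximal actions of arbitrary cohomogeneity on all symmetric spaces of noncompact type, and we solve their congruence problem (Theorem~\ref{th:main}). A maximal action is either a horospherical foliation of codimension one, or the canonical extension of a \emph{block} on a boundary component. These data are unique up to the symmetries of the Satake diagram. There are four kinds of blocks. The first two have a totally geodesic orbit and come from the classical theory of maximal subalgebras \cite{Dy,Kom}, whose tables we do not reproduce. The third kind lives on hyperbolic spaces and includes a new series on quaternionic hyperbolic spaces. The fourth kind corresponds to the simple roots with coefficient at least three in the highest root. Such roots exist in each exceptional root system and in no other. This accounts for the examples of type $(G_2)$, whose appearance is described as mysterious in \cite{BD}: they are the only members of cohomogeneity one in a family that extends over all exceptional root systems.

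As an application we obtain the moduli space of cohomogeneity one actions on every symmetric space of noncompact type (Theorem~\ref{th:C1}). For instance, $E_8^8/Spin_{16}$ carries exactly $71$ such actions with a singular orbit. The question of \cite{DDO} has an affirmative answer, and we find all cases in which the phenomenon occurs. We also describe the cohomogeneity two actions that are not subordinate to one of cohomogeneity one (Corollary~\ref{cor:C2}).

The two constructions and the use of Mostow's theorem are taken from \cite{BT13}, and the reduction to irreducible or diagonal actions follows \cite{DDO}. Proposition~\ref{prop:absorb} extends to all cohomogeneities a phenomenon found in \cite{SS}, where shape operators are used for the root systems $(B_r)$ and $(BC_r)$. Our argument is algebraic and does not use \cite{SS}, so it also gives a short proof of the classification obtained there.

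Section~\ref{sec:parabolic} fixes the notation and introduces the blocks. In Section~\ref{sec:nilpotent} we analyse the nilpotent construction with no assumption on the cohomogeneity. Section~\ref{sec:main} contains the classification of maximal actions, and Section~\ref{sec:C1} the moduli space in cohomogeneity one.

\section{Parabolic subgroups and blocks}\label{sec:parabolic}

The standard facts recalled in this section can be found in \cite{BT13} and \cite{Kn}.

\subsection{Parabolic subgroups}
Let $M=G/K$ be a symmetric space of noncompact type, where $G$ is the identity component of the isometry group $I(M)$ and $K$ fixes $o\in M$. The space may be reducible, with any scaling of its factors. We regard $I(M)$ as a subgroup of $\Aut(\g g)$. It contains all automorphisms that preserve each simple ideal. Let $\g g=\g k\oplus\g p$ be the Cartan decomposition at $o$, with involution $\theta$, and let $B$ be the Killing form. The symbol $\ominus$ refers to the inner product $\langle X,Y\rangle=-B(X,\theta Y)$, whereas $V^\perp$ is the orthogonal space of $V$ with respect to $B$.

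Choose a maximal abelian subspace $\g a\subset\g p$, with restricted roots $\Sigma$, simple roots $\Lambda$, root spaces $\g g_\lambda$ and root vectors $H_\lambda\in\g a$. We write $\g g_0=\g k_0\oplus\g a$ and $\g g=\g k\oplus\g a\oplus\g n$ as usual. For $X\in\g g_\lambda$ we have $[\theta X,X]=|X|^2H_\lambda$. If $X\ne0$, then $X,\theta X,H_\lambda$ span a copy of $\g{sl}_2(\R)$, which we denote by $\g{sl}(X)$.

A subset $\Phi\subset\Lambda$ determines the parabolic subalgebra
\[
\g q_\Phi=\g l_\Phi\oplus\g n_\Phi,\qquad \g l_\Phi=\g s_\Phi\oplus\g c_\Phi\oplus\g a_\Phi,\qquad \g q_\Phi^\perp=\g n_\Phi.
\]
Here $\g a_\Phi=\bigcap_{\alpha\in\Phi}\ker\alpha$, its centralizer is $\g l_\Phi$, the ideal $\g s_\Phi$ is the sum of the noncompact simple ideals of $\g l_\Phi$, and the ideal $\g c_\Phi$ lies in $\g k_0$. The orbit of $\g s_\Phi$ through $o$ is the boundary component $B_\Phi$, whose isometry algebra is $\g s_\Phi$ and whose simple roots are $\Phi$.

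Let $Z_\Phi\in\g a_\Phi$ satisfy $\alpha(Z_\Phi)=1$ for all $\alpha\in\Lambda\setminus\Phi$. For $k\neq0$ we denote by $\g n_\Phi^k$ the $k$-eigenspace of $\ad(Z_\Phi)$. Then $\g n_\Phi=\bigoplus_{k\geq1}\g n_\Phi^k$, $\g n_\Phi^{-k}=\theta\g n_\Phi^k$, and
\begin{equation}\label{eq:generate}
[\g n_\Phi^1,\g n_\Phi^k]=\g n_\Phi^{k+1}\qquad(k\geq1).
\end{equation}
The weight spaces of $\g a_\Phi$ in $\g n_\Phi^1$ are $\g n_\Phi^\alpha=\bigoplus_{\lambda\in\alpha+\Z\Phi}\g g_\lambda$, for $\alpha\in\Lambda\setminus\Phi$.

\begin{theorem}\cite{Mo55,Mo61}\label{th:Mostow}
A maximal proper subalgebra of a real semisimple Lie algebra is either parabolic or conjugate, by an inner automorphism, to a $\theta$-stable subalgebra.
\end{theorem}

\subsection{Maximal actions}
By the orbits of a subalgebra $\g h\subset\g g$ we mean those of the corresponding connected subgroup. An open orbit is all of $M$, so $\g h$ is transitive if and only if $\g h+\g k=\g g$. Otherwise we call $\g h$ \emph{intransitive}. A proper $\theta$-stable subalgebra is intransitive, because $\g p$ generates $\g g$, and its orbit through $o$ is totally geodesic.

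\begin{lemma}\label{lemma:maximal}
Every maximal intransitive subalgebra induces a maximal action, and every maximal action has the orbits of exactly one maximal intransitive subalgebra. A proper action of cohomogeneity one is maximal.
\end{lemma}
\begin{proof}
If the action of $\g h$ is subordinate to that of $\g h'$, the subalgebra generated by $\g h$ and $\g h'$ has the same orbits as $\g h'$. Together with the fact that each intransitive subalgebra lies in a maximal intransitive one, this proves the first sentence. Let a proper action of cohomogeneity one be subordinate to a nontransitive action. Each of its orbits of codimension one is open and closed in the orbit that contains it, and hence equal to it. There is at most one further orbit \cite{BB}, so the two actions have the same orbits.
\end{proof}

Thus we have to classify the maximal intransitive subalgebras up to conjugation by $I(M)$.

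\subsection{Classes of maximal actions}\label{subsec:classes}
For a line $\ell\subset\g a$ put
\[
\Phi_\ell=\{\alpha\in\Lambda:\alpha(\ell)=0\},\qquad \g h_\ell=\g q_{\Phi_\ell}\ominus\ell.
\]
This is an ideal of $\g q_{\Phi_\ell}$. Its orbits are those of $(\g a\ominus\ell)\oplus\g n$, and they form the \emph{horospherical foliation} of codimension one determined by $\ell$.

For $\Psi\subset\Lambda$ let $\hat\Psi$ consist of $\Psi$ and all simple roots orthogonal to $\Psi$. Then $\g s_\Psi$ is an ideal of $\g l_{\hat\Psi}$, so there is a projection homomorphism $\pi_\Psi\colon\g q_{\hat\Psi}\to\g s_\Psi$. For a subalgebra $\g b\subset\g s_\Psi$ we define
\[
\g b^\Lambda=\pi_\Psi^{-1}(\g b).
\]
The homomorphism $\pi_\Psi$ induces an equivariant fibration $M\to B_\Psi$ whose fibres are the orbits of $\g a_\Psi\oplus\g n_\Psi$. The orbits of $\g b^\Lambda$ are the preimages of the orbits of $\g b$. They are therefore the orbits of the \emph{canonical extension} $\g b\oplus\g a_\Psi\oplus\g n_\Psi$ of \cite{BT13}, and $\g b^\Lambda$ has the same cohomogeneity on $M$ as $\g b$ on $B_\Psi$.

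We define the blocks for $\g g$ itself; the definition will be applied to the algebras $\g s_\Psi$. When $\g g$ is simple and $\alpha\in\Lambda$ is fixed, we write $\g l$ and $\g n^k$ for $\g l_\Phi$ and $\g n_\Phi^k$ with $\Phi=\Lambda\setminus\{\alpha\}$. The largest $k$ with $\g n^k\ne0$ is the coefficient $d_\alpha$ of $\alpha$ in the highest root. For a proper subspace $\g w\subset\g n^1$ we put
\[
\g v=\g n^1\ominus\g w,\qquad \g b_{\alpha,\g w}=N_{\g l}(\g w)\oplus\g w\oplus\bigoplus_{k\geq2}\g n^k.
\]
This is the subalgebra used in the nilpotent construction. It is intransitive, since $(1-\theta)\g v$ is orthogonal to it and to $\g k$. A \emph{block} of $\g g$ is a subalgebra $\g b$ of one of the following types.
\begin{enumerate}
\item[(R)] \emph{Reductive.} The algebra $\g g$ is simple, and either $\g b$ is a maximal proper subalgebra and is $\theta$-stable, or $\g b=\g l$ for some $\alpha$ with $d_\alpha=1$.
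\item[(D)] \emph{Diagonal.} The algebra $\g g$ has two simple ideals, and $\g b$ is the graph of an isomorphism between them that commutes with $\theta$.
\item[(N)] \emph{Rank one.} The algebra $\g g$ has real rank one and $\g b=\g b_{\alpha,\g w}$, where $N_{\g k_0}(\g w)$ acts irreducibly on $\g v$ and $[\g g_{2\alpha},\theta\g w]\not\subset\g w$.
\item[(E)] \emph{Exceptional.} The algebra $\g g$ is simple and $\g b=\g b_{\alpha,0}$ for some $\alpha$ with $d_\alpha\geq3$.
\end{enumerate}
In rank one, $M$ is a hyperbolic space $\F H^{n+1}$ and $\g g_\alpha\cong\F^n$. The last condition in (N) says that $\g w$, or equivalently $\g v$, is not an $\F$-subspace. In particular $\F\neq\R$. In Bourbaki's numbering, the roots in (E) are
\[
\alpha_1\text{ in }G_2,\quad \alpha_2,\alpha_3\text{ in }F_4,\quad\alpha_4\text{ in }E_6,\quad\alpha_3,\alpha_4,\alpha_5\text{ in }E_7,\quad\alpha_2,\dots,\alpha_7\text{ in }E_8.
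\]

\subsection{Symmetries of the Satake diagram}
Put $D(\g g)=\Aut(\g g)\cap\Int(\g g^\C)$. The quotient $\Aut(\g g)/D(\g g)$ is the symmetry group of the Satake diagram of $\g g$ \cite{Ti}. Hence
\[
\Gamma=I(M)/D(\g g)
\]
consists of the symmetries of that diagram which interchange only isometric factors of $M$. We call two blocks of $\g g$ \emph{equivalent} if they are conjugate under $D(\g g)$, and we denote the set of equivalence classes by $\mathcal B(\g g)$. Let $I_*\subset I(M)$ be the subgroup that fixes $o$ and preserves $\g a$ and $\Lambda$. Then $I(M)=GI_*$, so $I_*$ maps onto $\Gamma$.

\begin{lemma}\label{lemma:D}
Let $\Psi\subset\Lambda$.
\begin{enumerate}[{\rm (i)}]
\item An element of $I_*\cap D(\g g)$ fixes $\g a$ pointwise and restricts to an element of $D(\g s_\Psi)$.
\item If $\g b_1,\g b_2\subset\g s_\Psi$ are conjugate under $D(\g s_\Psi)$, then $\g b_1^\Lambda,\g b_2^\Lambda$ are conjugate under $I(M)$.
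\end{enumerate}
\end{lemma}
\begin{proof}
An element as in (i) normalizes $\g q_\emptyset^\C$ and $\g g_0^\C$. So it lies in the Levi subgroup of $\Int(\g g^\C)$ with Lie algebra $\g g_0^\C$. This group is connected, centralizes $\g a$, and acts on $\g s_\Psi^\C$ by inner automorphisms.

For (ii) we use Matsumoto's theorem: the group of real points of a connected reductive real algebraic group is generated by its identity component and the real points of a maximal split torus \cite[14.4]{BoT}. Thus $D(\g s_\Psi)$ is generated by $\Int(\g s_\Psi)$ and the \emph{sign automorphisms}, which act on $\g g_\lambda$ by $\epsilon(\lambda)$ for a homomorphism $\epsilon\colon\Z\Psi\to\{\pm1\}$. Inner automorphisms are realized by the subgroup of $G$ with Lie algebra $\g s_\Psi$. Each $\epsilon$ extends to $\Z\Lambda$ and so defines an isometry of $M$. Both kinds of isometries preserve $\g q_{\hat\Psi}$ and commute with $\pi_\Psi$.
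\end{proof}

By (i), the group $\Gamma$ acts on the projective space $P(\g a)$ and on $\bigsqcup_{\Psi\subset\Lambda}\mathcal B(\g s_\Psi)$.

\section{The nilpotent construction}\label{sec:nilpotent}

Our first aim is to show that the subalgebras $\g b_{\alpha,\g w}$ give nothing new outside types (N) and (E). We then prove that the blocks are maximal and make these two types explicit. The following lemma and its proof are due to Kostant in the complex case \cite{Kos}.

\begin{lemma}\label{lemma:Kostant}
Each weight space of $\g a_\Phi$ in $\g n_\Phi$ is an irreducible $\g l_\Phi$-module.
\end{lemma}
\begin{proof}
As $\g l_\Phi$ is $\theta$-stable, a reducible weight space contains two nonzero orthogonal submodules $U,U'$. We have $[U,\theta U']\subset\g l_\Phi$ and $B([U,\theta U'],\g l_\Phi)=B([\g l_\Phi,U],\theta U')=0$, so $[U,\theta U']=0$. Take nonzero highest weight vectors $X\in U\cap\g g_\lambda$ and $X'\in U'\cap\g g_\mu$. The roots $\lambda,\mu$ are dominant for $\Phi$ and have the same nonzero restriction to $\g a_\Phi$, so $\langle\lambda,\mu\rangle>0$. Then $\theta X'$ has negative weight for $\g{sl}(X)$, and $[X,\theta X']\neq0$. This is a contradiction.
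\end{proof}

\begin{proposition}\label{prop:absorb}
Let $\g g$ be simple, $\Phi=\Lambda\setminus\{\alpha\}$, and let $\g w$ be a proper subspace of $\g n^1$ that is invariant under $\g s_\Phi$ and $\g a$. Then $\g b_{\alpha,\g w}$ lies in a proper $\theta$-stable subalgebra of $\g g$, unless $\g w=0$ and $d_\alpha\geq3$, or $\g g$ has rank one and $[\g g_{2\alpha},\theta\g w]\not\subset\g w$.
\end{proposition}
\begin{proof}
Suppose that the rank is one and $\g w$ is an $\F$-subspace. The orbit of $\g b_{\alpha,\g w}$ through $o$ is then a proper totally geodesic $\F$-hyperbolic subspace, and its stabilizer is $\theta$-stable. If $\g w=0$ and $d_\alpha\leq2$, we take $\g n^{-2}\oplus\g l\oplus\g n^2$. So we may assume that the rank is at least two and $\g w\neq0$.

The space $\g n^1$ is generated from $\g g_\alpha$ by the operators $\ad(\g g_\gamma)$, $\gamma\in\Phi$. Dually, a vector of $\g n^1$ annihilated by all $\g g_{-\gamma}$, $\gamma\in\Phi$, lies in $\g g_\alpha$. It follows that
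\begin{equation}\label{eq:walpha}
0\neq\g w\cap\g g_\alpha\neq\g g_\alpha.
\end{equation}
Let $\beta\in\Phi$ be adjacent to $\alpha$, and assume that $\beta+2\alpha\notin\Sigma$. For $0\neq X\in\g w\cap\g g_\alpha$, the algebra $\g{sl}(X)$ acts on $\g g_\beta\oplus\g g_{\beta+\alpha}$ with weights $\mp1$. Hence $\g g_{\alpha+\beta}=[X,\g g_\beta]\subset\g w$. For $0\neq Y\in\g g_\beta$, the space $\g g_\alpha$ has negative weight for $\g{sl}(Y)$ and is annihilated by $\theta Y$. Hence $\g g_\alpha=[\theta Y,\g g_{\alpha+\beta}]\subset\g w$, contrary to \eqref{eq:walpha}.

So $\beta+2\alpha\in\Sigma$ for every neighbour $\beta$ of $\alpha$. This means that $\alpha$ is the short simple root of $(G_2)$, $(B_r)$ or $(BC_r)$. In the first case either $\dim\g g_\alpha=1$, or $\g g$ is complex and $iH_\beta\in\g s_\Phi$ acts irreducibly on $\g g_\alpha\cong\C$. Both contradict \eqref{eq:walpha}.

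In the remaining cases we have $\alpha=\ve_r$ and $d_\alpha=2$ in the usual notation. The algebra $\g s_\Phi$ contains all $\g g_{\ve_i-\ve_j}$, the roots of $\g n^2$ are the $\ve_i+\ve_j$ and possibly the $2\ve_i$, and $\g w=\bigoplus_i\g w_i$ with $\g w_i\subset\g g_{\ve_i}$. Put $\g x=\g w\oplus\theta\g w$ and let $\g e$ be the normalizer of $\g x$ in $\g n^{-2}\oplus\g l\oplus\g n^2$. It is $\theta$-stable, and it contains the $\theta$-stable algebra $N_{\g l}(\g w)=\g s_\Phi\oplus N_{\g c_\Phi}(\g w)\oplus\g a_\Phi$. We show that it contains $\g n^2$ and $[\g x,\g x]$.

Let $i\neq j$ and $0\neq X\in\g w_i$. The algebra $\g{sl}(X)$ acts on $\g g_{\ve_j-\ve_i}\oplus\g g_{\ve_j}\oplus\g g_{\ve_j+\ve_i}$ with weights $-2,0,2$. So every element of $\g g_{\ve_i+\ve_j}$ has the form $[X,[X,Y]]$ with $Y\in\g g_{\ve_j-\ve_i}$, and its bracket with $\theta X$ is a multiple of $[X,Y]\in\g w_j$. The space $\g g_{\ve_i+\ve_j}$ commutes with $\g w$ and with $\theta\g w_k$ for $k\neq i,j$. Hence $\g g_{\ve_i+\ve_j}\subset\g e$. By $\g{sl}_2$-theory $\g g_{2\ve_i}=[\g g_{\ve_i-\ve_j},\g g_{\ve_i+\ve_j}]$, and therefore $\g n^{\pm2}\subset\g e$.

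It remains to consider $T=[X,\theta X']$ with $X,X'\in\g w_i$. For $W\in\g w_j$, $j\neq i$, we have
\[
[T,W]=[X,[\theta X',W]]-[\theta X',[X,W]]\in[\g x,\g e]\subset\g x.
\]
Thus $T\in\g g_0$ preserves $\g w_j$ for $j\ne i$. It also preserves $\g w_i=[\g g_{\ve_i-\ve_j},\g w_j]$, so $T\in N_{\g l}(\g w)$. We conclude that $\g e\oplus\g x$ is a $\theta$-stable subalgebra that contains $\g b_{\alpha,\g w}$ and meets $\g n^1$ in $\g w$.
\end{proof}

\begin{proposition}\label{prop:blocks}
Every block $\g b$ of $\g g$ is a maximal intransitive subalgebra, and $\g b^\perp$ generates $\g g$. The latter remains true if $B$ is multiplied by a positive constant on each simple ideal.
\end{proposition}
\begin{proof}
All blocks are intransitive. The blocks of type (D) and the first kind of type (R) are maximal proper subalgebras. In the other cases, let $\g b'\supset\g b$ be intransitive.

Assume that $\g b\supset\g l$. By Lemma~\ref{lemma:Kostant}, $\g b'$ is the sum of $\g l$ and some of the spaces $\g n^k$, and it does not contain $\g n^1$. If $d_\alpha=1$, it does not contain $\g n^{-1}$ either, and we are done. Let $d=d_\alpha\geq3$. The invariance of $B$, together with \eqref{eq:generate} and Lemma~\ref{lemma:Kostant}, gives
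\[
[\g n^{-k},\g n^{k+1}]=\g n^1\quad(1\leq k<d),\qquad[\g n^{-d},\g n^{d-1}]=\g n^{-1}.
\]
Since $\g n^{k+1}$ and $\g n^{d-1}$ lie in $\g b$, no $\g n^{-k}$ lies in $\g b'$. So $\g b'=\g b$.

Let $\g b$ be of type (N). Every intransitive subalgebra containing $\g b$ meets $\g g_\alpha$ exactly in $\g w$, by the irreducibility of $\g v$. Choose a maximal proper subalgebra $\g m\supset\g b'$. If $\g m$ is parabolic, it equals $\g q_\emptyset$, because it contains $\g a\oplus\g g_{2\alpha}$. Then $\g b'$ is graded and lies in $\g q_\emptyset$, so $\g b'=\g b$. Otherwise, by Theorem~\ref{th:Mostow}, $\g m$ is stable under the Cartan involutions at the points of a totally geodesic orbit $F$. The nearest point projection onto $F$ commutes with $A=\exp\g a$ and does not increase distances. So $F$ contains the unique axis $A\cdot o$ of $A$, and $\g m$ is $\theta$-stable. Then $[\g g_{2\alpha},\theta\g w]\subset\g m\cap\g g_\alpha=\g w$, which is excluded.

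We turn to $\g b^\perp$. If $\g b$ is $\theta$-stable, then $\g g=\g b\oplus\g b^\perp$, so the subalgebra generated by $\g b^\perp$ is a nonzero ideal. In type (D) it is not one of the two simple ideals, since $\g b$ contains neither. Hence it is $\g g$. In types (E) and (N) we have $\g b^\perp\supset\g n^1\oplus\theta\g v$. In type (E) this is $\g n^1\oplus\g n^{-1}$, which generates $\g g$. In type (N) it generates a subalgebra containing $\g a\oplus\g n$ and $\theta\g v$. That subalgebra is transitive and lies in no proper parabolic subalgebra, so it is $\g g$ by Theorem~\ref{th:Mostow}.
\end{proof}

For a block of type (N) or (E), the only proper parabolic subalgebra containing it is $\g q_{\Lambda\setminus\{\alpha\}}$. So different roots give inequivalent blocks of type (E). An equivalence between blocks of type (N) normalizes $\g q_\emptyset$, and hence lies in $AN(I_*\cap D(\g g))$. The group $AN$ preserves $\g b\cap\g b^\perp=\g w\oplus\g g_{2\alpha}$. Thus two such blocks are equivalent precisely when the subspaces $\g v\subset\F^n$ are congruent under $U_n$, $Sp_nSp_1$ or $Spin_7$, respectively. In both types the connected group of $\g b$ is closed, and its slice representation at $o$ is that of $N_{\g l\cap\g k}(\g w)$ on $\g v$. The cohomogeneity of $\g b$ is the cohomogeneity of this representation.

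A nonzero subspace $\g v\subset\F^n$ is \emph{protohomogeneous} if it is a line or its connected normalizer is transitive on its unit sphere. These subspaces are classified up to congruence in \cite{BB,BT07,DDR}. We call $\g v$ \emph{irreducible} if $N_{\g k_0}(\g v)$ acts irreducibly on it.

Let $\F=\HH$ and let $J_q$, $q\in\Imag\HH$, be the quaternionic structure of $\HH^n$. Define $\omega_q\in\g{so}(\g v)$ as $J_q$ followed by the orthogonal projection onto $\g v$. Let $V_\nu$ be the irreducible real representation of $\g{su}_2=\Imag\HH$ whose complexification has highest weight $\nu$. Its dimension is $\nu+1$ for even $\nu$ and $2\nu+2$ for odd $\nu$. We say that $\g v$ has \emph{spin type} $(\nu,m,t)$ if $\omega_q=t\rho_q$ for all $q$, where $\rho$ is an orthogonal representation on $\g v$ equivalent to the sum of $m$ copies of $V_\nu$.

\begin{proposition}\label{prop:rankone}
A subspace $\g v\subset\F^n$, $\F\in\{\C,\HH,\OO\}$, is irreducible if and only if it is protohomogeneous, or $\F=\HH$ and $\g v$ has spin type $(\nu,m,t)$ with $\nu\geq2$, $(\nu,m)\neq(2,1)$ and $t\neq0$. In the latter case the following holds, where $k=m\dim V_\nu$.
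\begin{enumerate}[{\rm (i)}]
\item The triple $(\nu,m,t)$ is a complete congruence invariant. It occurs in $\HH^n$ precisely when
\[
\textstyle -\frac1{\nu+2}<t<\frac1\nu,\ n\geq k,\quad\text{or}\quad t=\frac1\nu,\ n\geq\frac{k\nu}{2\nu+2},\quad\text{or}\quad t=-\frac1{\nu+2},\ n\geq\frac{k(\nu+2)}{2\nu+2}.
\]
\item The cohomogeneity is two if $(\nu,m)\in\{(2,2),(3,1),(4,1)\}$, and at least three otherwise.
\end{enumerate}
\end{proposition}
\begin{proof}
Protohomogeneous subspaces are irreducible. Let $\g v$ be irreducible. A symmetric operator on $\g v$ that commutes with the normalizer is then a scalar. For $\F=\C$ this shows that $\g v$ has constant K\"ahler angle, so it is protohomogeneous \cite{BB}. For $\F=\OO$ all subspaces of dimension different from $5$ are protohomogeneous \cite{BB,BT07}. If $\dim\g v=5$, the triple cross product of a basis of $\g w$ spans an invariant line in $\g v$.

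Let $\F=\HH$. The inner product and the $\omega_q$ are the components of the quaternionic Hermitian form on $\g v$. By Witt's theorem, an isometry between subspaces extends to an element of $Sp_n$ if and only if it intertwines the $\omega_q$. Hence the normalizer acts on $\g v$ through the compact Lie algebra
\[
\g d=\{(T,q)\in\g{so}(\g v)\oplus\Imag\HH:[T,\omega_p]=\omega_{[q,p]}\text{ for all }p\}.
\]
Write $\g d=\g c\oplus\g t$ as a sum of ideals, where $\g c$ is the centralizer of the $\omega_p$ and $\g t$ embeds in $\Imag\HH$. Note that $\g v$ is protohomogeneous whenever all $\omega_p$ lie in a division algebra of operators that is closed under transposition. Indeed, the centralizer of that algebra is an orthogonal, unitary or symplectic group.

If $\g t=0$, the $\omega_p$ lie in the commutant of $\g d$, which is such an algebra. Let $\dim\g t=1$. After a rotation of $\Imag\HH$, the central ideal $\g t$ is spanned by $(T,i/2)$. Then $[T,\omega_i]=0$, $[T,\omega_j]=\omega_k$ and $[T,\omega_k]=-\omega_j$, where $i,j,k$ are the quaternion units. If $\omega_j=0$ we conclude as before. Otherwise $T=\mu I$ for a complex structure $I$ and some $\mu>0$. Since $\ad(T)^2\omega_j=-\omega_j$, the operator $\omega_j$ anticommutes with $I$, and we get $\mu=1/2$ and $\omega_k=I\omega_j$. The symmetric operators $\omega_j^2$ and $I\omega_i$ commute with $\g d$, so they are scalars. Hence all $\omega_p$ lie in the quaternion algebra generated by $I$ and $\omega_j$.

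Finally, let $\g t=\{(\rho_q,q):q\in\Imag\HH\}$. The representation $\rho$ is isotypic, say of highest weight $\nu$, and $p\mapsto\omega_p$ is equivariant. If $\nu=0$, then $\omega=0$. If $\nu\geq1$, the adjoint representation occurs exactly once in the endomorphisms of the complex irreducible module of highest weight $\nu$. Therefore $\omega_p=S\rho_p$ for a unique operator $S$ commuting with $\rho$. By uniqueness $S$ is symmetric and commutes with $\g c$, so it is a scalar $t$. If $t=0$, $\nu=1$ or $(\nu,m)=(2,1)$, then $\g v$ is protohomogeneous. Conversely, if $\g v$ has spin type with $t\ne0$, its connected normalizer acts as $SU_2\times C$, where $C=SO_m$ for even $\nu$ and $C=Sp_m$ for odd $\nu$. This action is irreducible.

(i) The relation $[\omega_i,\omega_j]=2t\omega_k$ determines $t$ and then $\rho$, and Witt's theorem gives the congruence. For the existence we use Gram matrices, as in \cite{DDR}. The natural map $\HH\otimes_\R\g v\to\HH^n$ has Gram operator $1+t\sum_{p\in\{i,j,k\}}E_p\otimes\rho_p$, where $E_p(q)=-qp$. The subspace exists if and only if this operator is positive semidefinite of rank at most $4n$. The $E_p$ define the representation $V_1$, and the Casimir operator of $V_\nu$ is $-\nu(\nu+2)$. By the Clebsch--Gordan formula the eigenvalues are $1-t\nu$ and $1+t(\nu+2)$, with multiplicities $2k(\nu+2)/(\nu+1)$ and $2k\nu/(\nu+1)$. This gives (i).

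(ii) For $\nu=2$ we have $\g v=\R^3\otimes\R^m$, of cohomogeneity $\min(3,m)$. For $(3,1)$ and $(4,1)$ we get the isotropy representations of $G_2/SO_4$ and $SU_3/SO_3$. If $m=1$, then $\dim\g v/C$ is $\nu+1$ for even $\nu$ and $2\nu-1$ for odd $\nu$. If $m\geq2$, it is at least its value for $m=2$, and so at least $2\nu+1$ or $4\nu-6$, respectively. In all remaining cases these numbers are at least $6$, and $\dim SU_2=3$.
\end{proof}

\begin{proposition}\label{prop:exceptional}
A block of type {\rm(E)} has cohomogeneity one if $\g g$ is $\g g_2^2$ or $\g g_2^\C$, cohomogeneity two if $\g g$ is $\g f_4^4$ or $\g f_4^\C$ and $\alpha=\alpha_3$, and cohomogeneity at least three otherwise.
\end{proposition}
\begin{proof}
For $\g g_2^2$ and $\g g_2^\C$ the slice representations are $\R^2$ and $\C^2$ for $SO_2$ and $U_2$. For $\g f_4^4$ and $\g f_4^\C$ with $\alpha=\alpha_3$ they are $\R^3\otimes\R^2$ and $\C^3\otimes\C^2$ for $SO_3\times SO_2$ and $SU_3\times U_2$. The other algebras of type $(F_4)$ are $\g e_6^2$, $\g e_7^{-5}$ and $\g e_8^{-24}$. For $\alpha=\alpha_3$ they have $\dim\g n^1=12,24,48$ and $\dim(\g l\cap\g k)=7,16,39$, respectively.

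In every other case, $\alpha$ is the middle node of a subdiagram $A_5$, a spin node of a subdiagram $D_6$, the node $\alpha_7$ of a subdiagram $E_7$, or the long root of a subdiagram $C_3$. Each of these subsystems contains three orthogonal roots $\lambda_1,\lambda_2,\lambda_3$ of $\g n^1$ whose differences are not roots. The equivariant map $\g n^1\to\g p$, $X\mapsto[\theta X,X]$, sends $\sum X_i$ with $X_i\in\g g_{\lambda_i}$ to $\sum|X_i|^2H_{\lambda_i}$. Its image therefore contains a three-dimensional cone in $\g a$. A $K$-orbit meets $\g a$ in a finite set, so the cohomogeneity is at least three.
\end{proof}

\section{The classification of maximal actions}\label{sec:main}

We now have all the ingredients for our main result.

\begin{theorem}\label{th:main}
Let $M$ be a Riemannian symmetric space of noncompact type. An isometric action of a connected Lie group on $M$ is maximal if and only if it is orbit equivalent to one of the following:
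\begin{enumerate}[{\rm (1)}]
\item The action of $\g h_\ell$, where $\ell$ is a line in $\g a$. Its orbits form a horospherical foliation of codimension one.
\item The action of $\g b^\Lambda$, where $\Psi\subset\Lambda$ and $\g b$ is a block of $\g s_\Psi$ of type {\rm(R)}, {\rm(D)}, {\rm(N)} or {\rm(E)}. It has the orbits of the canonical extension of the action of $\g b$ on $B_\Psi$.
\end{enumerate}
The subalgebras in {\rm(1)} and {\rm(2)} are, up to conjugation, exactly the maximal intransitive subalgebras of $\g g$. This list induces a bijection from
\[
\Bigl(P(\g a)\sqcup\bigsqcup_{\Psi\subset\Lambda}\mathcal B(\g s_\Psi)\Bigr)\Big/\Gamma
\]
onto the set of orbit equivalence classes of maximal actions on $M$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lemma:maximal} it is enough to work with subalgebras. All subalgebras in the list are intransitive.

\medskip
\emph{The list is complete.} Let $\g h$ be maximal intransitive. Choose a parabolic subalgebra, possibly $\g g$, that is minimal among those containing $\g h$. After conjugation it is some $\g q_\Phi$. Let $\bar{\g h}$ be the projection of $\g h$ to $\g l_\Phi$.

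Suppose first that $\bar{\g h}$ does not project onto $\g s_\Phi$. Its projection lies in a maximal proper subalgebra $\g r\subset\g s_\Phi$, which is not parabolic by the choice of $\g q_\Phi$. By Theorem~\ref{th:Mostow} we may assume that $\g r$ is $\theta$-stable. A maximal subalgebra of a semisimple Lie algebra either contains all simple ideals but one, or contains all but two and is diagonal in these two (see \cite{Dy,DDO}). So $\g r=\g b\oplus\g s_{\Phi\setminus\Psi}$, where $\Psi$ consists of one or two components of $\Phi$ and $\g b$ is a block of type (R) or (D). As $\Phi\subset\hat\Psi$, we get $\g h\subset\g b^\Lambda$, and equality follows from maximality.

Now suppose that $\bar{\g h}$ projects onto $\g s_\Phi$. By Levi's theorem it contains a subalgebra that projects isomorphically onto $\g s_\Phi$. There is no nonzero homomorphism from $\g s_\Phi$ to the compact Lie algebra $\g c_\Phi\oplus\g a_\Phi$, so $\g s_\Phi\subset\bar{\g h}$. If $\bar{\g h}$ does not project onto $\g a_\Phi$, then $\g h\subset\g q_\Phi\ominus\ell\subset\g h_\ell$ for some line $\ell\subset\g a_\Phi$, and hence $\g h=\g h_\ell$.

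We are left with the case that for each $H\in\g a_\Phi$ there is $T\in\g c_\Phi$ with $H+T\in\bar{\g h}$. The operators $\ad(H)$ and $\ad(T)$ commute, the first is symmetric, and the second is skew. So $\ad(H)$ is a polynomial in $\ad(H+T)$. For $H=Z_\Phi$ the operator $\ad(Z_\Phi+T)$ is invertible on each $\g n_\Phi^k$. By induction on $k$, every element of $Z_\Phi+T+\g n_\Phi$ is conjugate to $Z_\Phi+T$ under $\exp\g n_\Phi$. We may thus assume that $Z_\Phi+T\in\g h$. Then $\g h$ is $\ad(Z_\Phi)$-invariant, which gives
\[
\g h=\bar{\g h}\oplus\g u,\qquad\g u=\g h\cap\g n_\Phi.
\]
The space $\g u$ is invariant under $\bar{\g h}$, and therefore under $\g s_\Phi$ and $\g a_\Phi$.

If $\g u=\g n_\Phi$, then $\g h+\g k\supset\g q_\Phi+\g k=\g g$, which is impossible. By \eqref{eq:generate} there is $\alpha\in\Lambda\setminus\Phi$ such that $\g w=\g u\cap\g n_\Phi^\alpha$ is a proper subspace of $\g n_\Phi^\alpha$. Let $\Psi$ be the component of $\alpha$ in $\Phi\cup\{\alpha\}$. Then $\Phi\subset\hat\Psi$, and $\g n_\Phi^\alpha$ is the space $\g n^1$ attached to $\alpha$ in the simple algebra $\g s_\Psi$. The ideal of $\g l_{\hat\Psi}$ complementary to $\g s_\Psi$ centralizes $\g w$, so $\pi_\Psi(\bar{\g h})$ normalizes $\g w$. Since $\g u$ is graded by $\g a_\Phi$, it follows that $\pi_\Psi(\g h)$ lies in the subalgebra $\g b=\g b_{\alpha,\g w}$ of $\g s_\Psi$. By maximality $\g h=\g b^\Lambda$, and $\g b$ is maximal intransitive in $\g s_\Psi$.

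We apply Proposition~\ref{prop:absorb} to $\g s_\Psi$. If $\g b$ lies in a proper $\theta$-stable subalgebra, it equals that subalgebra. This forces $\g w=0$ and $d_\alpha=1$, so $\g b$ is of type (R). Otherwise either $\g b$ is of type (E), or $\Psi=\{\alpha\}$ and $[\g g_{2\alpha},\theta\g w]\not\subset\g w$. In the last case, an invariant subspace $\g w'$ strictly between $\g w$ and $\g g_\alpha$ would give an intransitive subalgebra $\g b_{\alpha,\g w'}\supsetneq\g b$. Hence $\g v$ is irreducible and $\g b$ is of type (N).

\medskip
\emph{The members of the list are maximal.} Let $\g h$ be $\g h_\ell$ or $\g b^\Lambda$, and put $\Phi=\Phi_\ell$ or $\Phi=\hat\Psi$, respectively. Let $\g h'\supset\g h$ be maximal intransitive. Then $\g a_\Phi$ normalizes $\g h'$. For $\g b^\Lambda$ this is clear, as $\g a_\Phi\subset\g h$. For $\g h_\ell$, Lemma~\ref{lemma:maximal} shows that $\g h'$ is the only maximal intransitive subalgebra with the orbits of $\g h_\ell$, and $A$ permutes these orbits. Moreover $\g h'\cap\g q_\Phi=\g h$, because $\g h_\ell$ has codimension one in $\g q_\Phi$, or by Proposition~\ref{prop:blocks}.

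Assume that $\g h'\neq\g h$. Then $\g h'$ contains a nonzero $X\in\g n_\Phi^{-k}$ for some $k\geq1$. If $k\geq2$, we have $[X,\g n_\Phi^1]\neq0$, since $B([X,\g n_\Phi^1],\g n_\Phi^{k-1})=B(X,\g n_\Phi^k)\neq0$. As $\g n_\Phi\subset\g h'$, we can therefore take $k=1$, and even $X\in\theta\g n_\Phi^\beta$ for some $\beta\in\Lambda\setminus\Phi$. Now $[X,\g n_\Phi^\beta]\subset\g h'\cap\g l_\Phi\subset\g h$. For $Y\in\g l_\Phi\cap\g h^\perp$ we obtain
\[
B([Y,X],\g n_\Phi^\beta)=B(Y,[X,\g n_\Phi^\beta])=0,
\]
and hence $[Y,X]=0$. For $\g h_\ell$ we let $Y$ span $\ell$ and get $\beta(\ell)=0$, so $\beta\in\Phi$. This is a contradiction. For $\g b^\Lambda$, the space $\g s_\Psi\cap\g b^\perp$ annihilates $X$. By Proposition~\ref{prop:blocks}, so does $\g s_\Psi$. The vectors in $\theta\g n_\Phi^\beta$ annihilated by $\g s_\Psi$ form an $\g l_\Phi$-submodule, which by Lemma~\ref{lemma:Kostant} is the whole space. In particular $\g s_\Psi$ centralizes $\g g_{-\beta}$. So $\beta$ is orthogonal to $\Psi$, and again $\beta\in\Phi$.

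\medskip
\emph{Congruence.} With $\g h$ and $\Phi$ as in the previous step, we claim that $\g q_\Phi$ is the smallest parabolic subalgebra $\g q$ such that
\[
\g q^\perp\subset\g h\subset\g q.
\]
It clearly has this property, and any such $\g q$ satisfies $\g q^\perp\subset\g h\cap\g h^\perp$. For $\g h_\ell$ and for types (R) and (D), the algebra $\g h\cap\g l_\Phi$ is $\theta$-stable. Then $\g h\cap\g h^\perp=\g n_\Phi$, and so $\g q\supset\g q_\Phi$. For types (N) and (E) we get in the same way $\g h\cap\g h^\perp\subset\g n_{\Phi\setminus\{\alpha\}}$. Hence $\g q=\g q_{\Phi'}$ with $\Phi'\supset\Phi\setminus\{\alpha\}$. Since $\g n_{\Phi'}\subset\g h$ and $\g g_\alpha\not\subset\g h$, also $\alpha\in\Phi'$. The claim follows.

Let $\sigma\in I(M)$ map a member $\g h_1$ of the list to a member $\g h_2$, with associated sets $\Phi_1$ and $\Phi_2$. By the claim, $\sigma\g q_{\Phi_1}=\g q_{\Phi_2}$. Let $Q$ be the connected group with Lie algebra $\g q_{\Phi_2}$. The minimal parabolic subalgebras in $\g q_{\Phi_2}$ are conjugate under $Q$, and the normalizer of $\g q_\emptyset$ in $I(M)$ is $ANI_*$. So $\sigma=g\gamma$ with $g\in Q$ and $\gamma\in I_*$, and $\gamma\Phi_1=\Phi_2$.

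The algebra $\g h_\ell$ contains $\g s_{\Phi_\ell}$. For $\g b^\Lambda$, the set $\Psi$ is the union of those components of $\hat\Psi$ whose simple ideals are not contained in $\g b^\Lambda$. The element $g$ acts on $\g q_{\Phi_2}/\g n_{\Phi_2}$ by an inner automorphism, so it preserves these properties, and it normalizes every ideal of $\g q_{\Phi_2}$. There are thus two possibilities. Either $\g h_i=\g h_{\ell_i}$ with $\gamma\ell_1=\ell_2$, or $\g h_i=\g b_i^\Lambda$ with $\gamma\Psi_1=\Psi_2$ and $\gamma\g b_1$ conjugate to $\g b_2$ under $\Int(\g s_{\Psi_2})$. In both cases the data lie in one $\Gamma$-orbit. Conversely, data in one $\Gamma$-orbit give conjugate subalgebras by Lemma~\ref{lemma:D}.
\end{proof}

The connected groups in Theorem~\ref{th:main} are closed. For types (R) and (D) this holds because a block is the full stabilizer of its totally geodesic orbit. So every nontransitive action is subordinate to a proper maximal one. If all components of $\Sigma$ are of type $(A)$, $(B)$, $(C)$ or $(D)$, that action is a horospherical foliation or the canonical extension of an action with a totally geodesic orbit.

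\begin{corollary}\label{cor:C2}
A proper action of cohomogeneity two on $M$ is subordinate to no action of cohomogeneity one if and only if it is orbit equivalent to the canonical extension of one of the following blocks:
\begin{enumerate}[{\rm (1)}]
\item A block of type {\rm(R)} and cohomogeneity two.
\item A block of type {\rm(D)} whose two factors have rank two.
\item A block of spin type $(2,2,t)$, $(3,1,t)$ or $(4,1,t)$, $t\neq0$, on a quaternionic hyperbolic space.
\item The block $\g b_{\alpha_3,0}$ of $\g f_4^4$ or $\g f_4^\C$.
\end{enumerate}
\end{corollary}
\begin{proof}
Such an action is subordinate to a proper maximal action of cohomogeneity two. The two actions have the same generic orbits, and hence, being proper and isometric, the same orbits. The slice representation of a block of type (D) is the isotropy representation of one factor, so its cohomogeneity is the rank of that factor. The assertion now follows from Theorem~\ref{th:main} and Propositions~\ref{prop:rankone} and~\ref{prop:exceptional}.
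\end{proof}

\section{The moduli space of cohomogeneity one actions}\label{sec:C1}

In this section we make the bijection of Theorem~\ref{th:main} explicit in cohomogeneity one.

Berndt and Tamaru \cite{BT04} proved that a totally geodesic singular orbit of a cohomogeneity one action on an irreducible space is either reflective, or congruent to one of five submanifolds related to $G_2$. A reflective submanifold occurs precisely when its complementary reflective submanifold has rank one. In that case the stabilizer is the fixed algebra of an involution $\sigma$ commuting with $\theta$, and the fixed algebra of $\sigma\theta$ has real rank one. We select these pairs from Berger's classification \cite{Be}, taking account of low-dimensional isomorphisms. For example, $\g{sp}_3(\R)\subset\g{su}_{3,3}$ appears because $\g{so}^*_6\cong\g{su}_{1,3}$. Adding the five exceptions gives Table~\ref{table}. Each entry is one conjugacy class under $\Aut(\g s)$, with the understanding that the two entries indexed by $p,q$ are identified when $p=q$.

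\begin{table}[ht]
\footnotesize
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{ll}
\hline
$\g s$&$\g b$\\ \hline
$\g{so}_{1,n}$, $n\geq2$&$\g{so}_{1,k}\oplus\g{so}_{n-k}$ $(0\leq k\leq n-2)$\\
$\g{su}_{1,n}$, $n\geq2$&$\g s(\g u_{1,k}\oplus\g u_{n-k})$ $(0\leq k\leq n-1)$;\ \ $\g{so}_{1,n}$\\
$\g{sp}_{1,n}$, $n\geq2$&$\g{sp}_{1,k}\oplus\g{sp}_{n-k}$ $(0\leq k\leq n-1)$;\ \ $\g u_{1,n}$\\
$\g f_4^{-20}$&$\g{so}_9$;\ \ $\g{so}_{1,8}$;\ \ $\g{sp}_{1,2}\oplus\g{sp}_1$\\ \hline
$\g{sl}_n(\R)$, $n\geq3$&$\g{gl}_{n-1}(\R)$;\ \ $\g{sp}_2(\R)$ if $n=4$\\
$\g{sl}_n(\C)$, $n\geq3$&$\g{gl}_{n-1}(\C)$;\ \ $\g{sl}_3(\R)$ if $n=3$;\ \ $\g{sp}_2(\C)$ if $n=4$\\
$\g{sl}_n(\HH)$, $n\geq3$&$\g{gl}_{n-1}(\HH)\oplus\g{sp}_1$;\ \ $\g{sl}_3(\C)\oplus\g u_1$ if $n=3$\\
$\g{so}_{p,q}$, $2\leq p\leq q$,&$\g{so}_{p-1,q}$;\ \ $\g{so}_{p,q-1}$;\\
\quad$(p,q)\neq(2,2),(3,3)$&\quad$\g u_{1,n}$ if $(p,q)=(2,2n)$;\ \ $\g g_2^2$ if $(p,q)=(3,4)$\\
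$\g{su}_{p,q}$, $2\leq p\leq q$,&$\g u_{p-1,q}$;\ \ $\g u_{p,q-1}$;\\
\quad$(p,q)\neq(2,2)$&\quad$\g{sp}_{1,n}$ if $(p,q)=(2,2n)$;\ \ $\g{sp}_3(\R)$ if $(p,q)=(3,3)$\\
$\g{sp}_{p,q}$, $2\leq p\leq q$&$\g{sp}_{p-1,q}\oplus\g{sp}_1$;\ \ $\g{sp}_{p,q-1}\oplus\g{sp}_1$\\
$\g{sp}_n(\F)$, $\F\in\{\R,\C\}$, $n\geq3$&$\g{sp}_{n-1}(\F)\oplus\g{sp}_1(\F)$\\
$\g{so}^*_{2n}$, $n\geq5$&$\g{so}^*_{2n-2}\oplus\g{so}^*_2$\\
$\g{so}_n(\C)$, $n=5$ or $n\geq7$&$\g{so}_{n-1}(\C)$;\ \ $\g g_2^\C$ if $n=7$\\ \hline
$\g g_2^2$&$\g{sl}_3(\R)$;\ \ $\g{su}_{1,2}$\\
$\g g_2^\C$&$\g{sl}_3(\C)$\\
$\g f_4^4$&$\g{so}_{4,5}$\\
$\g f_4^\C$&$\g{so}_9(\C)$\\
$\g e_6^2$&$\g f_4^4$\\
$\g e_6^{-14}$&$\g f_4^{-20}$\\
$\g e_6^{-26}$&$\g{so}_{1,9}\oplus\R$;\ \ $\g{sl}_3(\HH)\oplus\g{sp}_1$\\ \hline
\end{tabular}
\medskip
\caption{Reductive blocks of cohomogeneity one with a singular orbit.}\label{table}
\end{table}

Three kinds of entries receive a \emph{label}. For $\g{so}_{3,4}\subset\g{so}_{4,4}$ and $\g{so}_7(\C)\subset\g{so}_8(\C)$, it is one of the three end nodes of the diagram $D_4$. For $\g u_{1,n}\subset\g{so}_{2,2n}$ with $n\geq3$ odd, it is one of the two half-spin nodes of the Satake diagram. We regard the Satake diagram of $\g s_\Psi$ as a subdiagram of that of $\g g$.

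\begin{theorem}\label{th:C1}
The orbit equivalence classes of proper cohomogeneity one actions of connected Lie groups on a symmetric space $M$ of noncompact type correspond bijectively to the $\Gamma$-orbits of the following data:
\begin{enumerate}[{\rm (1)}]
\item A line $\ell\subset\g a$. The orbits form a horospherical foliation.
\item A simple root $\alpha$. The orbits are those of $\g a\oplus(\g n\ominus\R X)$, where $0\neq X\in\g g_\alpha$.
\item A connected subset $\Psi\subset\Lambda$ and an entry of Table~\ref{table} for $\g s_\Psi$, together with a label if that entry has one.
\item An unordered pair of orthogonal simple roots $\alpha,\beta$ and an isomorphism between the Satake diagrams of $\g s_{\{\alpha\}}$ and $\g s_{\{\beta\}}$.
\item A simple root $\alpha$ with $2\alpha\in\Sigma$ and the congruence class of a protohomogeneous subspace of $\g g_\alpha\cong\F^n$ that has dimension at least two and is not an $\F$-subspace.
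\item A component of $\Lambda$ of type $(G_2)$.
\end{enumerate}
The actions in {\rm(3)--(6)} are the canonical extensions of the corresponding blocks and have a singular orbit. The group $\Gamma$ moves lines, roots, labels and diagram isomorphisms in the natural way. It does not change the entries of the table or the congruence classes in {\rm(5)}.
\end{theorem}

\begin{proof}
By Lemma~\ref{lemma:maximal} and Theorem~\ref{th:main}, we have to list the equivalence classes of blocks of cohomogeneity one and to describe how $\Gamma$ acts on them.

Type (E) gives (6), by Proposition~\ref{prop:exceptional}. Type (N) gives (5), and also (2) for $2\alpha\in\Sigma$, where $\dim\g v=1$. The diagrams of $\g{sp}_{1,n+1}$ and $\g f_4^{-20}$ have no symmetry. The symmetry for $\g{su}_{1,n+1}$ is complex conjugation, which preserves the dimension and the K\"ahler angle of $\g v$, and hence its class. A block of type (D) has cohomogeneity one precisely when its factors have rank one. Two graphs are equivalent if and only if the isomorphisms differ by elements of the groups $D$ of the factors, that is, if they induce the same isomorphism of Satake diagrams. This gives (4).

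Let $\g b\subset\g s=\g s_\Psi$ be of type (R). If its totally geodesic orbit is a hypersurface, then $B_\Psi$ is a real hyperbolic space (see \cite{BT13}), and we get (2) for $2\alpha\notin\Sigma$. Otherwise $\g b$ is the stabilizer of a totally geodesic singular orbit and appears in Table~\ref{table}. Conversely, each entry is maximal intransitive by Lemma~\ref{lemma:maximal}, and $B$ is nondegenerate on it. By Theorem~\ref{th:main}, applied to $B_\Psi$, it is a block of type (R).

The $\Aut(\g s)$-class of $\g b$ splits into as many equivalence classes as the index of the image of its normalizer in $\Aut(\g s)/D(\g s)$. Leave aside $\g{so}_{4,4}$, $\g{so}_8(\C)$ and $\g u_{1,n}\subset\g{so}_{2,2n}$. Then the quotient, when nontrivial, is generated by the following automorphisms, which normalize $\g b$ in its standard position:
\begin{itemize}
\item $\theta$, for $\g{sl}_n(\R)$, $\g{sl}_n(\HH)$, $\g e_6^{-26}$ and the complex algebras not mentioned below;
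\item $\theta$ and complex conjugation, for $\g{sl}_n(\C)$;
\item $\theta$ and a reflection in a coordinate hyperplane, for $\g{so}_{2n}(\C)$;
\item a reflection in a coordinate hyperplane, for $\g{so}_{p,q}$;
\item the outer involution defining $\g b$, for $\g e_6^2$, $\g e_6^{-14}$ and the symplectic subalgebras of $\g{su}_{p,q}$;
\item complex conjugation, for the other subalgebras of $\g{su}_{p,q}$ and for $\g{so}^*_{2n}\subset\g{su}_{n,n}$.
\end{itemize}
So these entries are single equivalence classes, and $\Gamma$ preserves them.

For $\g{so}_{4,4}$ and $\g{so}_8(\C)$ the same automorphisms generate a subgroup of index three. The block has nonzero fixed vectors in exactly one of the three eight-dimensional representations, and triality permutes these transitively. So there are three classes, distinguished by the label. Finally, the normalizer of $\g u_{1,n}$ in $O_{2,2n}$ is generated by $U_{1,n}$ and complex conjugation, whose determinant is $(-1)^{n+1}$. There is one class for even $n$, and there are two for odd $n$. In the latter case $\g{su}_{1,n}$ has nonzero fixed vectors in exactly one of the half-spin modules $\bigwedge^{\rm even}\C^{n+1}$ and $\bigwedge^{\rm odd}\C^{n+1}$, and this gives the label. The labels are defined in terms of representations, so $\Gamma$ acts on them through the Satake diagram.
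\end{proof}

For the foliations (1) and (2) we recover the results of \cite{BT03,So2}. The labels in (3) and the isomorphisms in (4) are the only sources of inequivalent extensions of orbit equivalent blocks of cohomogeneity one on a given boundary component. Both do produce examples. On $SL_4(\C)/SU_4$, the holomorphic and the antiholomorphic diagonal actions on $\R H^3\times\R H^3$ are orbit equivalent, but their extensions are not. On $SO^0_{5,5}/SO_5SO_5$, the three labels of $\g{so}_{3,4}\subset\g{so}_{4,4}$ fall into two $\Gamma$-orbits. This answers the question in \cite[Remark~1.1]{DDO}.

When $\Sigma$ is reduced, there are finitely many actions with a singular orbit, and Theorem~\ref{th:C1} turns their enumeration into a count on the diagram. Take $\g e_8^8$, for which $\Gamma$ is trivial. There are $36$ subdiagrams of type $A$, and each of the seven of type $A_3$ contributes a second block. The subdiagram $D_4$ contributes three blocks, the four larger subdiagrams of type $D$ one each, and there are $21$ pairs of orthogonal simple roots. The total is $71$. For the exceptional spaces with reduced root system the same count gives:
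\begin{center}
\small
\renewcommand{\arraystretch}{1.3}
\setlength{\tabcolsep}{4pt}
\begin{tabular}{ccccccccccccccc}
\hline
$\g g_2^2$&$\g g_2^\C$&$\g f_4^4$&$\g f_4^\C$&$\g e_6^6$&$\g e_6^2$&$\g e_6^{-26}$&$\g e_6^\C$&$\g e_7^7$&$\g e_7^{-5}$&$\g e_7^{-25}$&$\g e_7^\C$&$\g e_8^8$&$\g e_8^{-24}$&$\g e_8^\C$\\ \hline
5&6&16&23&25&17&10&38&55&20&23&83&71&27&107\\ \hline
\end{tabular}
\end{center}
The first two numbers agree with \cite{BT13} and \cite{BD}. For $SL_n(\R)/SO_n$ the number is $\binom n2$ if $n$ is even and $\binom n2-1$ if $n$ is odd.

\begin{corollary}
The congruence classes of connected, properly embedded homogeneous hypersurfaces of $M$ are parametrized as follows. There is one class for each $\Gamma$-orbit of type {\rm(1)} in Theorem~\ref{th:C1}, a family indexed by $[0,\infty)$ for each $\Gamma$-orbit of type {\rm(2)}, and a family indexed by $(0,\infty)$ for each $\Gamma$-orbit of types {\rm(3)--(6)}.
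\end{corollary}
\begin{proof}
An orbit of codimension one determines the other orbits as its equidistant sets. So a congruence of hypersurfaces is an orbit equivalence. In (1) the group $A$ permutes the orbits transitively. In (2) there is exactly one minimal leaf \cite{BT03}, and a sign automorphism with $\epsilon(\alpha)=-1$ interchanges its two sides. The distance to that leaf is therefore a complete invariant. In (3)--(6) the distance to the singular orbit is a complete invariant.
\end{proof}

\end{document}
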